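\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\OO{{\mathcal O}}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\Res{{\rm Res}}
\def\Pic{{\rm Pic}}
\def\Reg{{\rm Reg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Cubefree values of polynomial discriminants in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a random monic integer polynomial of degree $n$ with coefficients in $[-H,H]$. We prove that, as $n\to\infty$, the probability that the discriminant of $f$ is cubefree tends to the expected Euler product, uniformly for $H\geq\exp((\log n)^3)$.

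In the same range, we obtain the expected densities of squarefree discriminants and of maximal orders up to a single exceptional prime, which must lie between $H^{(1/2+c)n}$ and $H^{(3/4+\epsilon)n}$. We do not exclude this prime unconditionally. We show that it would be excluded by a bound $n^{O(n)}X^{1+c}$ for the number of fields of degree $n$ and discriminant at most $X$.
\end{abstract}

\section{Introduction}

This paper concerns the square factors of the discriminant $\Delta(f)$ of a random polynomial
$$f(x)=x^n+a_1x^{n-1}+\cdots+a_n$$
whose degree tends to infinity. Throughout, the $a_i$ are independent and uniformly distributed among the integers in $[-H,H]$.

In fixed degree, the subject is well understood. Ordering polynomials by $\max|a_i|^{1/i}$, Bhargava, Shankar, and Wang~\cite{BSW} proved that $\Delta(f)$ is squarefree with the density predicted by local considerations. They also proved that $\Z[x]/(f)$ is a maximal order with density $\zeta(2)^{-1}$, as suggested by a local computation of Lenstra (see~\cite{ABZ}). As the degree grows, their squarefree densities converge to
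$$\beta_2=\frac12\prod_{p\geq3}\Bigl(1-\frac{3p-1}{p^2(p+1)}\Bigr).$$
This is an iterated limit, in which the height goes to infinity first. The proof counts symmetric matrices whose entries would in our setting have size about $H^{1/n}$, so it gives no information when $H$ is subexponential in $n$. Approaches through the $abc$ conjecture~\cite{Poonen}, or through the uniform Bombieri--Lang theorem as in~\cite{BP}, also require the degree to be fixed.

In growing degree, much is known about irreducibility and Galois groups \cite{BreuillardVarju,BKK,BG,BBK}, but far less about square factors of $\Delta(f)$. For suitable bounded coefficients, Blachar, Breuillard, and Kozma~\cite{BBK} show that with high probability \emph{some} prime divides $\Delta(f)$ exactly once. In the setting of Charles's arithmetic Bertini theorem~\cite{Charles}, where $H$ is exponential in $n$, Xiaozong Wang~\cite{Wang} treats the primes up to a small power of $H$. Since $|\Delta(f)|$ can be as large as $H^{2n}$, a density theorem has to treat primes up to a power of $H^n$.

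We prove such a theorem for cubefree values. To describe the density, put
$$a(p)=\frac{p-1}{p^2(p+1)},\qquad b(p)=\frac{p^2-1}{p^4(p^2+1)}.$$
Let $\beta_3(2)=5/8$ and $\beta_3(3)=227/270$, and for $p\geq5$ let
\begin{equation}\label{eqbeta}
\beta_3(p)=\Bigl(1-\frac1p\Bigr)\Bigl(1+(p+2)a(p)+\binom p2\bigl(a(p)^2+b(p)\bigr)\Bigr).
\end{equation}
The product $\beta_3=\prod_p\beta_3(p)$ is slightly less than $1/2$.

\begin{theorem}\label{thmcube}
As $n\to\infty$, uniformly for integers $H\geq\exp((\log n)^3)$, the probability that $\Delta(f)$ is cubefree tends to $\beta_3$.
\end{theorem}

For squarefree values and for maximal orders, we obtain the expected densities up to one prime.

\begin{theorem}\label{thmsquare}
There is an absolute constant $c>0$ with the following property. Fix $\epsilon>0$, and call a prime $p$ \emph{exceptional} if
\begin{equation}\label{eqwindow}
H^{(1/2+c)n}<p<H^{(3/4+\epsilon)n}.
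\end{equation}
Then, as $n\to\infty$, uniformly for integers $H\geq\exp((\log n)^3)$:
\begin{itemize}
\item[\rm(a)] the probability that $\Delta(f)$ is either squarefree, or a squarefree integer times the square of an exceptional prime, tends to $\beta_2$;
\item[\rm(b)] the probability that $f$ is irreducible, and that the index of $\Z[x]/(f)$ in its maximal order is either $1$ or an exceptional prime, tends to $\zeta(2)^{-1}$.
\end{itemize}
\end{theorem}

We expect that an exceptional prime occurs with probability tending to $0$, but we have not been able to prove this. The squarefree problem thus remains open in our range. Because the lower limit in \eqref{eqwindow} exceeds $H^{n/2}$ by a power, the problem does reduce to an upper bound for the number $N_n(X)$ of number fields of degree $n$ and absolute discriminant at most $X$, with an exponent larger than the conjectured exponent $1$.

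\begin{corollary}\label{corfields}
Let $c$ be as in Theorem~\ref{thmsquare}, and suppose that $N_n(X)\leq n^{O(n)}X^{1+c}$ for all $n\geq2$ and $X\geq1$. Then Theorem~\ref{thmsquare} holds with no exceptional primes.
\end{corollary}

\noindent The uniform bound of Lemke Oliver and Thorne~\cite{LOT} has exponent $O((\log n)^2)$, so it does not supply this hypothesis.

All three statements come from the following tail estimate.

\begin{theorem}\label{thmtail}
There is an absolute constant $c>0$ with the following property. Fix $\epsilon>0$ and $M\geq2$, and let $n\to\infty$ with $H\geq\exp((\log n)^3)$. Outside an event of probability $O(1/M)+o(1)$, where the first implied constant is absolute, $f$ is irreducible and at most one prime $p>M$ satisfies $p^2\mid\Delta(f)$. If there is such a prime, then it satisfies \eqref{eqwindow} and $p^3\nmid\Delta(f)$.
\end{theorem}

Let us outline the proof. For large $p$, the condition $p^2\mid\Delta(f)$ essentially means that $f\in\fm^2$ for a maximal ideal $\fm=(p,x-r)$ of $\Z[x]$. When $p\leq H^{n/200}$, a sum-product estimate shows that either $f$ is equidistributed modulo $\fm^2$, or $\fm$ contains an unusually small polynomial. In the second case we perturb $f$ by multiples of that polynomial. When $p\leq H^{(1/2-\eta)n}$, we bound the number of $f\in\fm^2$ by means of two determinants, and sum over $\fm$. At the other end, suppose that $p^3\mid\Delta(f)$ with $p\geq H^{(1/2+\eta)n}$. The cofactor $\Delta(f)/p^3$ is then small enough that $f$ moves in a pencil on which this cofactor still divides the discriminant, and we sieve the pencil by cubic residues.

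Both arguments fail at the \emph{critical size} $p\approx H^{n/2}$, where there are as many ideals $\fm$ as polynomials $f$. The situation resembles Hooley's treatment of $(d-1)$-free values of a polynomial of degree $d$~\cite{Hooley}, but we need to gain a power of $H^n$. To do so, we pass an auxiliary curve $A=0$ through $\fm$. In the order $\Z[x]/(A)$, the polynomial $f$ is an abnormally short vector in the square of an ideal. We then prove that the square of a random Arakelov class of this order is exponentially unlikely to have such a vector. The proof combines Riemann--Roch with an arithmetic form of Castelnuovo's base-point-free pencil trick. (Averages over Arakelov classes are also used in~\cite{BVem}, for the opposite purpose of producing short vectors.)

Section~\ref{secsmall} contains the local computations and treats the primes up to $H^{n/200}$. Sections~\ref{secbelow} and~\ref{seccritical} treat the primes below and near the critical size, and Section~\ref{secsieve} contains the sieve on pencils. The results stated above are deduced in Section~\ref{secmain}.

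\section{A uniformity estimate for primes up to $H^{n/200}$}\label{secsmall}

\subsection{Notation and preliminaries}

We always assume that $\log H\geq(\log n)^3$ and that $n$ is large. All terms $o(1)$ tend to $0$ as $n\to\infty$, uniformly in $H$ and in all auxiliary polynomials and ideals. Put $L=n\log H$. Then $\log L\ll(\log H)^{1/3}$, so that
$$L^{O(1)}=H^{o(1)},\qquad L^{O(n)}=e^{o(L)}.$$
Write $\|w\|$ for the largest absolute value of a coefficient of a polynomial $w$, and set
$$B(d,Y)=\{w\in\Z[x]:\deg w<d,\ \|w\|\leq Y\},\qquad B[\lambda]=B(\lambda n,H^\lambda).$$
For fixed $\lambda>0$ we have $\#B[\lambda]=e^{(\lambda^2+o(1))L}$. Our random polynomial is uniform in $V=x^n+B(n,H)$. We also use the larger box $V^+=x^n+B(n,H+H/n)$, which satisfies $\#V^+\ll\#V$.

A \emph{point} of norm $p$ is an ideal $\fm=(p,x-r)$ of $\Z[x]$ with $p$ prime. We put $J_\fm=(p,(x-r)^2)$. The ideals $\fm\supset J_\fm\supset\fm^2$ have indices $p$, $p^2$, $p^3$.

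For $v,w$ of degree at most $n$, Hadamard's inequality gives
\begin{equation}\label{eqres}
|\Res(v,w)|\leq n^{O(n)}\|v\|^{\deg w}\|w\|^{\deg v}.
\end{equation}
In particular $|\Delta(F)|\leq e^{(2+o(1))L}$ for $F\in V^+$. If a lattice of rank at most $n$ has successive minima $\mu_i$ with respect to a symmetric convex body, then the number of its elements in the body is
\begin{equation}\label{eqminima}
e^{O(n\log n)}\prod_i\max(1,\mu_i^{-1});
\end{equation}
the lower bound is elementary, and for the upper bound see~\cite{Henk}.

We say that a set \emph{covers} a subgroup $\Lambda\subset\Z[x]$ if it meets every coset of $\Lambda$. In the next two lemmas, $d$ is a positive integer and $Y\geq1$.

\begin{lemma}\label{lemequi}
Suppose that $B(d,Y)$ covers $\Lambda$, and let $Y'\geq10dY$. Then the proportion of $B(d,Y')$ lying in any given coset of $\Lambda$ is between $\frac12[\Z[x]:\Lambda]^{-1}$ and $2[\Z[x]:\Lambda]^{-1}$.
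\end{lemma}

\begin{proof}
Any coset can be translated to any other by an element of $B(d,Y)$. So the number of elements of $B(d,Y')$ in a given coset, multiplied by the index, lies between $\#B(d,Y'-Y)$ and $\#B(d,Y'+Y)$.
\end{proof}

\begin{lemma}\label{lemgen}
Suppose that $B(d,Y)$ covers a point $\fm$. Then $\fm$ is generated by its elements in $B(d+1,3Y)$, and $B(2d,7dY^2)$ covers $\fm^2$.
\end{lemma}

\begin{proof}
Let $\fa$ be the ideal generated by $\fm\cap B(d+1,3Y)$. If $w\in B(d,Y)$, then $w\pm1$ and $xw$ are congruent modulo $\fa$ to elements of $B(d,Y)$. By induction, so is every polynomial. Applying this to the elements of $\fm$ shows that $\fa=\fm$. Now choose $A_1,A_2\in\fm\cap B(d+1,3Y)$ spanning $\fm/\fm^2$. Every class modulo $\fm^2$ contains some $w_0+w_1A_1+w_2A_2$ with $w_i\in B(d,Y)$.
\end{proof}

\subsection{Local densities}

For a Haar-random monic polynomial of degree $n\geq2$ over $\Z_p$, the probability that $p^2$ divides the discriminant is $O(p^{-2})$ uniformly in $n$, by Yamamura's formula \cite[(1)]{BSW}. The probability that the polynomial defines a maximal order is $1-p^{-2}$, by Lenstra's result \cite[Proposition~3.5]{ABZ}. We need one more computation.

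\begin{lemma}\label{lemlocal}
Fix $p$, and let $f$ be a Haar-random monic polynomial of degree $n$ over $\Z_p$. As $n\to\infty$, the law of $v_p(\Delta(f))$ converges to a probability distribution on $\Z_{\geq0}$. This distribution gives mass $\beta_3(p)$ to $\{0,1,2\}$, and its mass on $\{0,1\}$ is the factor at $p$ of $\beta_2$.
\end{lemma}

\begin{proof}
Write the reduction of $f$ as a monic squarefull polynomial $\prod P^{e_P}$ times a squarefree polynomial coprime to it, and put $|P|=p^{\deg P}$. The probability of a given squarefull part tends to
$$\Bigl(1-\frac1p\Bigr)\prod_P\frac{|P|^{-e_P}}{1+|P|^{-1}},$$
and these limits sum to $1$. By Hensel's lemma, given the reduction of $f$, the factors of $f$ lifting the $P^{e_P}$ are independent and uniform. The valuations of their discriminants are almost surely finite, and add up to $v_p(\Delta(f))$. This proves convergence.

The factor lifting $P^e$ contributes at least $(e-1)\deg P$, so only three types can contribute at most $2$.
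\begin{itemize}
\item Let $\deg P=1$ and $e=2$. For odd $p$, the contribution is $j\geq1$ with probability $(1-1/p)p^{1-j}$. For $p=2$ it is at least $2$, with equality with probability $1/2$.
\item Let $\deg P=1$ and $e=3$. The contribution is $2$ with probability $1-1/p$ if $p\neq3$, and it exceeds $2$ if $p=3$.
\item Let $\deg P=2$ and $e=2$. The contribution is $2$ with probability $1-p^{-2}$ if $p\neq2$, and it exceeds $2$ if $p=2$.
\end{itemize}
There are $p$ choices of a linear $P$ and $\binom p2$ choices of a quadratic $P$. Summing gives \eqref{eqbeta} for $p\geq5$, the same formula with $p+1$ in place of $p+2$ for $p=3$, and $5/8$ for $p=2$. The mass on $\{0,1\}$ is $(1-1/p)(1+p\,a(p))=1-(3p-1)/(p^2(p+1))$ for odd $p$, and $1/2$ for $p=2$.
\end{proof}

\subsection{Reducible polynomials and strong divisibility}

For the rest of this section, put $Y=H^{1/20}$. The next proposition uses an argument of Rivin~\cite{Rivin}, together with the Ekedahl sieve in the form of the double discriminant (compare~\cite{Bhargava}).

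\begin{proposition}\label{propstrong}
With probability $1-o(1)$, the polynomial $f$ is irreducible, and for every prime $p>Y$ with $p^2\mid\Delta(f)$ there is a point $\fm$ of norm $p$ with $f\in\fm^2$.
\end{proposition}

\begin{proof}
Fix $a_n\neq0$ and a prime $\ell\in[H^{1/2},2H^{1/2}]$ not dividing $a_n$. Each of the $\ell^{n-1}$ possible reductions of $f$ modulo $\ell$ has probability $O(\ell^{1-n})$. In a factorization of $f$ into two monic factors, there are at most $n$ choices for the degrees and $H^{o(1)}$ choices for the constant terms. These being chosen, at most $\ell^{n-2}$ reductions remain. So $f$ is reducible with probability at most $H^{-1/2+o(1)}$.

Next, let $f_0=f-a_n$ and
$$D(t)=\Delta(f_0+t)=\pm n^n\prod_{f'(\gamma)=0}(f_0(\gamma)+t).$$
The discriminant $E$ of $D(t)$ is a polynomial in $a_1,\ldots,a_{n-1}$ of degree $O(n^2)$, which does not vanish at $f_0=x^n-x$. So $E\neq0$ with probability $1-o(1)$, and then $E$ has $L^{O(1)}$ prime factors. Suppose that $p>Y$, so that $p>n$, and that $\gcd(f,f')$ has degree at least $2$ modulo $p$. Then $a_n$ is a multiple root of $D$ modulo $p$. Hence $p\mid E$, and $a_n$ lies in one of at most $n$ classes modulo $p$. Given $a_1,\ldots,a_{n-1}$ with $E\neq0$, this happens for some $p>Y$ with probability at most $L^{O(1)}/Y=o(1)$.

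If instead the gcd has degree $1$, then up to a unit $\Delta(f)$ is the discriminant of a factor $(x-r)^2+pb(x-r)+pb'$ of $f$ over $\Z_p$. This is divisible by $p^2$ only if $p\mid b'$, that is, only if $f\in(p,x-r)^2$.
\end{proof}

\subsection{Ordinary and special points}

The following is a version of the sum-product argument of Glibichuk and Konyagin~\cite{GK}.

\begin{lemma}\label{lemsumproduct}
Let $\fm$ be a point of norm $p\geq3$, let $d$ be a positive integer, and let $Z\geq1$. If $S$ is the image of $B(d,Z)$ in $\Z[x]/\fm=\F_p$, then the image of $B(2d,6dZ^2)$ has at least $\frac13\min(|S|^2,p)$ elements.
\end{lemma}

\begin{proof}
Let $\Xi$ be the set of quotients $(s_1-s_2)/(s_3-s_4)$ with $s_i\in S$ and $s_3\neq s_4$. If $\Xi\neq\F_p$, choose $\xi\in\Xi$ with $\xi+1\notin\Xi$. Then $|S+(\xi+1)S|=|S|^2$. If $\Xi=\F_p$, averaging gives a nonzero $\xi\in\Xi$ for which $s_1+\xi s_2=s_3+\xi s_4$ has at most $|S|^2+|S|^4/(p-1)$ solutions. Then $|S+\xi S|\geq\frac12\min(|S|^2,p-1)$ by Cauchy--Schwarz. In either case, multiply the sumset by the denominator of $\xi$.
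\end{proof}

\begin{proposition}\label{propmedium}
With probability $1-o(1)$, both of the following hold.
\begin{itemize}
\item[\rm(a)] There is no point $\fm$ of norm $p\in(Y,H^{n/200}]$ with $f\in\fm^2$.
\item[\rm(b)] At most $(\log L)^{3/2}$ primes are norms of points $\fm$ with $f\in J_\fm$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\fm=(p,x-r)$ have norm in $(Y,H^{n/200}]$. Choose a nonzero $A=A_\fm\in\fm$ with $\|A\|\leq Y$ and of least possible degree $d$. Then $d\geq1$. The polynomials of degree less than $d$ with coefficients in $[0,Y]$ are distinct modulo $\fm$, so $Y^d\leq p$ and $d\leq n/10$. By two applications of Lemma~\ref{lemsumproduct}, there is a set $U_\fm\subset B(4d,Y^5)$ of polynomials that are distinct modulo $\fm$, with
$$\#U_\fm\geq\tfrac1{27}\min(Y^{4d},p).$$
Call $\fm$ \emph{ordinary} if $p\leq Y^{4d}$, and \emph{special} otherwise.

If $\fm$ is ordinary, then $B(4d,28Y^5)$ covers $\fm$ by the Cauchy--Davenport theorem. So $B(8d,Y^{11})$ covers $\fm^2$ by Lemma~\ref{lemgen}, and Lemma~\ref{lemequi} gives
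\begin{equation}\label{eqordinary}
\Pr(f\in J_\fm)\leq2p^{-2},\qquad\Pr(f\in\fm^2)\leq2p^{-3}.
\end{equation}
The first bound also holds for all points of norm $p\leq Y$, since $B(2,p)$ covers $J_\fm$.

We claim that only $o(\#V)$ irreducible $f\in V$ lie in $J_\fm$ for some special $\fm$. Fix $A$ of degree $d$. We count the pairs $(f,\fm)$ with $f\in V\cap J_\fm$ irreducible, $\fm$ special, and $A_\fm=A$. Let $A^\flat$ be the product of the distinct primitive irreducible factors of $A$ of positive degree.

There are $L^{O(1)}$ points $\fm$ for which $r$ is a multiple root of $A^\flat$ modulo $p$. For these points, the map $(f,\fm,w)\mapsto(f+w,\fm)$, with $w\in U_\fm$, is injective and has $f+w\in V^+$. So they account for at most $L^{O(1)}Y^{-4d}\#V$ pairs.

For each remaining point, $r$ is a root modulo $p$ of exactly one irreducible factor $G$ of $A^\flat$, and it is a simple root of $G$. Let $e=\deg G$, and let $G^k$ exactly divide $A$. By Siegel's lemma~\cite{BV}, $G$ has a nonzero multiple in $B(2e,\sqrt{2e}\,M(G)^2)$, where $M(G)\leq(nY)^{1/k}$ is the Mahler measure. If $k\geq3$, this multiple contradicts the minimality of $d$. So $k\leq2$. Put $A_1=A$ if $k=1$ and $A_1=A'$ if $k=2$. Then $G\mid A_1$ and $A_1\in\fm\setminus J_\fm$. The map
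$$(f,\fm,w)\longmapsto(F,\fm)=(f+A_1w,\fm)\qquad(w\in U_\fm)$$
is injective, because $F$ modulo $J_\fm$ determines $w$ modulo $\fm$. Moreover $F\in V^+$, $G\nmid F$, and $F,G\in\fm$. Thus $p$ divides the nonzero integer $\Res(F,G)$, and each $F$ is paired with $L^{O(1)}$ points. We again obtain at most $L^{O(1)}Y^{-4d}\#V$ pairs. The claim follows on summing over $A$, since
$$L^{O(1)}\sum_{d\geq1}(3Y)^{d+1}Y^{-4d}=o(1).$$

Part (a) now follows from Proposition~\ref{propstrong} and the second bound in \eqref{eqordinary}. By the first bound, the expected number of points $\fm$ with $f\in J_\fm$ that are ordinary or have norm at most $Y$ is $O(\sum_{p\leq e^L}1/p)=O(\log L)$. Also, a nonzero $\Delta(f)$ has $O(1)$ prime factors exceeding $H^{n/200}$. Part (b) follows from Markov's inequality.
\end{proof}

\section{A uniformity estimate below the critical size}\label{secbelow}

\begin{lemma}\label{lemdet}
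Let $\fm$ be a point of norm $p=e^{\delta L}$. Suppose that $\fm^2$ contains $e^{\varphi L}\geq2$ irreducible elements of $V$. Then there are $\kappa,\sigma\in[0,1]$ with
\begin{equation}\label{eqthree}
\varphi\leq\kappa\sigma+o(1),\qquad\sigma\leq2-4\delta+o(1),\qquad 3\delta\leq1-\varphi+(1-\kappa)(1-\sigma)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Fix one such element $f$. Consider the lattice of polynomials of degree less than $n$ in $\fm^2$, with the norm $\|\cdot\|$. Let $\mu_1\leq\cdots\leq\mu_k$ be those of its successive minima that are at most $2H$, attained by independent vectors $v_1,\ldots,v_k$. Subtracting $f$ from the other elements shows that $k\geq1$ and, by \eqref{eqminima}, that
\begin{equation}\label{eqphi}
e^{\varphi L}\leq e^{o(L)}\prod_{i\leq k}\frac{2H}{\mu_i}.
\end{equation}
Define $\kappa$ and $\sigma$ by $k=\kappa n$ and $\mu_1=(2H)^{1-\sigma}$. The first inequality follows.

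The ring $\Z[x]/\fm^3$ has length $6$, and the image in it of the ideal $(f,v_1)\subset\fm^2$ has length at most $2$. So $p^4$ divides $\Res(f,v_1)$, which is nonzero since $f$ is irreducible. The second inequality follows from \eqref{eqres}.

For the third, put $j=n-k$. Consider the polynomials $x^av_i$ with $0\leq a\leq j$, and $x^af$ with $0\leq a<j$. No nonzero proper subspace of the field $\Q[x]/(f)$ is stable under multiplication by $x$, so the $x^av_i$ span this field. Our polynomials therefore span the space of all polynomials of degree less than $n+j$. Furthermore, those obtained from $v_1,\ldots,v_i$ span a space of dimension at least $i+j$. We can thus extract a basis consisting of $j+1$ vectors of norm $\mu_1$, one vector of norm at most $\mu_i$ for each $2\leq i\leq k$, and $j$ vectors of norm at most $2H$. All of them lie in $\fm^2$, so their determinant is a nonzero multiple of $p^3$. Hence
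$$p^3\leq n^{O(n)}\mu_1^{\,j}\,(\mu_1\cdots\mu_k)\,(2H)^j.$$
Combining this with \eqref{eqphi} gives the third inequality.
\end{proof}

\begin{proposition}\label{propbelow}
Fix $\eta>0$. Only $o(\#V)$ irreducible $f\in V$ lie in $\fm^2$ for some point $\fm$ of norm between $H^{n/200}$ and $H^{(1/2-\eta)n}$.
\end{proposition}

\begin{proof}
There are $O(e^{2\delta L})$ points of norm in $[e^{\delta L},2e^{\delta L}]$, and there are $O(L)$ such ranges to consider. It is therefore enough to show that $\varphi\leq1-2\delta-\eta'$ for some fixed $\eta'>0$ and all large $n$.

Suppose not, and pass to a subsequence along which $\delta,\varphi,\kappa,\sigma$ converge. In the limit, $\tau=1-2\delta$ lies in $(0,1)$ and $\varphi\geq\tau$. So \eqref{eqthree} gives
$$\kappa\sigma\geq\tau,\qquad\sigma\leq2\tau,\qquad(1-\kappa)(1-\sigma)\geq\tfrac12(1-\tau).$$
The first two inequalities imply that $\kappa\geq1/2$ and $\sigma\geq\tau$. The third then forces $\kappa=1/2$ and $\sigma=\tau$, which contradicts the first.
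\end{proof}

\section{A uniformity estimate at the critical size}\label{seccritical}

In this section we prove the following.

\begin{proposition}\label{propcritical}
There is an absolute constant $c>0$ such that, for large $n$, at most $H^{(1-c)n}$ irreducible $f\in V$ lie in $\fm^2$ for some point $\fm$ of norm between $H^{(1/2-c)n}$ and $H^{(1/2+c)n}$.
\end{proposition}

\subsection{An auxiliary curve through a typical point}

\begin{lemma}\label{lemcover}
Fix $\lambda\in(0,1)$ and $0<\delta_0<\delta_1<\lambda^2$. There is a constant $c_1>0$ such that, for every prime $p\in[e^{\delta_0L},e^{\delta_1L}]$, the box $B[\lambda]$ covers all but at most $e^{-c_1L}p$ of the points of norm $p$.
\end{lemma}

\begin{proof}
Choose $\lambda_1,\lambda_2>0$ with $\lambda_1^2>\delta_1$, $\lambda_2^2<\delta_0$, and $\lambda_1+\lambda_2<\lambda$. Put $c_1=\lambda_2^2/10$. Let $B$ be either of the boxes $B[\lambda_i]$. As $p>2H$, two distinct elements of $B$ agree at no more than $n$ residues $r$ modulo $p$. So there are at most $p\,\#B+n(\#B)^2$ triples $(r,w,w')$ with $w,w'\in B$ and $w(r)\equiv w'(r)$. By the inequalities of Markov and Cauchy--Schwarz, the image of $B$ modulo $(p,x-r)$ has at least $e^{-2c_1L}\min(\#B,p)$ elements for all but $\frac12e^{-c_1L}p$ values of $r$.

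For the values of $r$ that remain, the images $S$ and $T$ of the two boxes satisfy $|S||T|\geq p^{1+5c_1}$. For $a\not\equiv0\pmod p$, the bilinear bound gives
$$\Bigl|\sum_{s\in S,\,t\in T}e^{2\pi iast/p}\Bigr|\leq\sqrt{p|S||T|}\leq p^{-2c_1}|S||T|.$$
By Fourier inversion, every residue is a sum of $\lceil1/c_1\rceil$ products $st$. Such a sum is represented by an element of $B[\lambda]$.
\end{proof}

For the rest of this section, fix
$$\lambda=0.715,\qquad u=10^{-6},\qquad m=\lfloor\lambda n\rfloor,\qquad Q=\tfrac12e^{uL},$$
and an integer $W\equiv2\pmod4$ with $H^\lambda\leq W\leq H^\lambda+4$. Call a polynomial $A$ \emph{admissible} if
\begin{equation}\label{eqA}
A=x^{m+1}+W(x^m-1)+4E\quad\mbox{with }E\in B[0.714],
\end{equation}
and if $A\in\fq\setminus J_\fq$ for at least $Q/L^2$ points $\fq$ of norm in $[Q,2Q]$. There are at most $e^{\lambda^2L}$ admissible polynomials. All of them are Eisenstein at $2$, and hence irreducible.

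\begin{lemma}\label{lemaux}
Let $\fm$ be a point of norm $p>2H$ that is covered by $B[0.71]$. Then $\fm\setminus J_\fm$ contains an admissible polynomial.
\end{lemma}

\begin{proof}
Choose $E_0\in B[0.71]$ such that $A_0=x^{m+1}+W(x^m-1)+4E_0$ lies in $\fm$. By Lemma~\ref{lemgen}, there is an $A_1\in\fm\setminus J_\fm$ in $B(0.71n+1,3H^{0.71})$. Let $A=A_0+4A_1w$, with $w$ uniformly random in $B[0.003]$. Then $A$ lies in $\fm$ and has the form \eqref{eqA}.

By Lemma~\ref{lemcover}, there are $\gg Q^2/L$ points $\fq$ of norm in $[Q,2Q]$ that are covered by $B[0.002]$. At most $2nQ$ of them contain $A_1$. By Lemma~\ref{lemequi}, each of the others contains $A$ with probability at least $1/(4Q)$. So the expected number of points of norm in $[Q,2Q]$ containing $A$ is $\gg Q/L$.

This number never exceeds $2nQ$. Varying the constant term of $w$ shows that $A\in J_\fm$ with probability at most $H^{-0.003}$. Hence some $A\notin J_\fm$ lies in $\gg Q/L$ of these points. Since $\Delta(A)\neq0$, only $L^{O(1)}$ points $\fq$ have $A\in J_\fq$.
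\end{proof}

We record the archimedean shape of an admissible $A$. By Rouch\'e's theorem, $A$ has exactly one root within $1/m$ of each $m$th root of unity. At these roots we have $|A'|\asymp mW$. Comparing with the constant term, we see that the remaining root has absolute value $\asymp W$, and there $|A'|=e^{O(n)}W^m$. Consequently
\begin{equation}\label{eqgenus}
M(A)\asymp W,\qquad g:=\frac{\log|\Delta(A)|}{2L}=\lambda^2+o(1).
\end{equation}

\subsection{Short vectors in squares of Arakelov classes}

Fix an admissible $A$. Let $R=\Z[\alpha]=\Z[x]/(A)$, with fraction field $K$. We do not know that $R$ is maximal, so we work with its invertible ideals.

A \emph{divisor} is a pair $D=(\fa,t)$. Here $\fa$ is an invertible fractional ideal of $R$, and $t=(t_\iota)$ is a family of positive real numbers, indexed by the embeddings $\iota:K\to\C$ and invariant under complex conjugation. Put
$$\Gamma(D)=\{v\in\fa:|\iota v|\leq t_\iota\mbox{ for all }\iota\},\qquad h(D)=\frac{\log\#\Gamma(D)}L,\qquad\deg D=\frac1L\log\frac{\prod_\iota t_\iota}{N\fa}.$$
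Divisors form a group under multiplication of both components, which we write additively. Let $\mathcal P$ be its quotient by the principal divisors $(aR,(|\iota a|)_\iota)$ with $a\in K^\times$. Both $h$ and $\deg$ are defined on $\mathcal P$, and the subgroup $\mathcal G$ of classes of degree $0$ is compact. Any divisor whose ideal is principal has its class in $2\mathcal P$. For $s\in\R$, write $[s]$ for the divisor $(R,t)$ of degree $s$ with all $t_\iota$ equal.

Let $r(D)$ be the dimension of the $\Q$-span of $\Gamma(D)$. Adding $[s]$ divides all successive minima by $e^{sL/(m+1)}$. So, for $s\geq0$, formula \eqref{eqminima} gives
\begin{equation}\label{eqrank}
h(D)-h(D-[s])-o(1)\ \leq\ \frac{r(D)}{m+1}\,s\ \leq\ h(D+[s])-h(D)+o(1).
\end{equation}
In particular, adding $[s]$ with $s=o(1)$ changes $h$ by $o(1)$.

The dual of $\fa$ under the trace form is $\fa^{-1}A'(\alpha)^{-1}$. Put $D^*=(\fa^{-1}A'(\alpha)^{-1},t^{-1})$, a divisor of degree $2g-\deg D$. By transference~\cite{Banaszczyk}, the successive minima of $D^*$ are the reciprocals of those of $D$, up to factors $n^{O(1)}$. Together with \eqref{eqminima} and Minkowski's second theorem, this gives the Riemann--Roch formula (compare~\cite{GS})
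\begin{equation}\label{eqRR}
h(D)=h(D^*)+\deg D-g+o(1).
\end{equation}

Using the Haar probability measure on $\mathcal G$, define
$$\mathcal N(s)=\int_{\mathcal G}\bigl(\#\Gamma(2C+[s])-1\bigr)\,dC.$$
This is the mean number of nonzero short vectors in a class of degree $s$ in $2\mathcal P$. It is nondecreasing in $s$, and the integral is unchanged if $[s]$ is replaced by any class of degree $s$ in $2\mathcal P$.

\begin{proposition}\label{propmean}
For $0\leq s\leq g$, we have $\mathcal N(s)\leq e^{((s-g)/2+3u+o(1))L}$.
\end{proposition}

\begin{proof}
Each point $\fq$ in the definition of admissibility gives an invertible prime ideal of $R$, which we also denote by $\fq$. Let $D=(\fa,t)$ have degree $s\leq g$. By considering norms, we see that a nonzero $v\in\Gamma(D)$ lies in $\fa\fq^2$ for only $O(1)$ of these primes. Each divisor $(\fa\fq^2,t)$ has degree at least $s-2u$. Summing over $\fq$ and averaging over $D$ in $2\mathcal P$, we obtain
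\begin{equation}\label{eqstep}
\mathcal N(s-2u)\leq e^{(-u+o(1))L}\mathcal N(s).
\end{equation}
It is therefore enough to prove that $\mathcal N(g)\leq e^{2uL}$ for large $n$.

Suppose that $\mathcal N(g)>e^{2uL}$. The map $D\mapsto D^*$ preserves $2\mathcal P$ and our averaging measures. So \eqref{eqstep} and \eqref{eqRR} give
\begin{equation}\label{eqsides}
\begin{aligned}
1+\mathcal N(g-2u)&\leq e^{(-u+o(1))L}\mathcal N(g),\\
1+\mathcal N(g+4u)&\leq e^{(4u+o(1))L}\bigl(1+\mathcal N(g-4u)\bigr)\leq e^{(2u+o(1))L}\mathcal N(g).
\end{aligned}
\end{equation}
Let $k=\lfloor2un/\lambda\rfloor$ and $\Phi=(R,(\max(1,|\iota\alpha|)^k)_\iota)$. Then $\deg\Phi=2u+o(1)$ by \eqref{eqgenus}. By \eqref{eqsides}, the mean of
$$e^{uL}\#\Gamma(D-[2u])+e^{uL}\#\Gamma(D-\Phi)+e^{-2uL}\#\Gamma(D+\Phi+[2u]),$$
over the classes $D\in2\mathcal P$ of degree $g$, is at most $e^{o(L)}$ times the mean of $\#\Gamma(D)$. So a single $D$ satisfies all three of the inequalities
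\begin{align}
h(D-[2u])&\leq h(D)-u+o(1),\label{eqD1}\\
h(D-\Phi)&\leq h(D)-u+o(1),\label{eqD2}\\
h(D+\Phi+[2u])&\leq h(D)+2u+o(1).\label{eqD3}
\end{align}
We show that they are incompatible.

By \eqref{eqD1} and \eqref{eqrank}, we have $r(D)\geq(1/2-o(1))m$. The set $\Gamma(D+\Phi)$ contains $\alpha^j\Gamma(D)$ for $0\leq j\leq k$, and no nonzero proper subspace of $K$ is stable under $\alpha$. Hence $r(D+\Phi)\geq\min(m+1,r(D)+k)$, and so
\begin{equation}\label{eqrankgain}
\frac{r(D+\Phi)}{m+1}\geq\frac12+2u-o(1).
\end{equation}

Next we apply the pencil trick. Consider the map $(v,v')\mapsto v+\alpha^kv'$ on $\Gamma(D)^2$. After doubling the radii, which changes $h$ by $o(1)$, its image lies in $\Gamma(D+\Phi)$, and two pairs with the same image differ by $(\alpha^kw,-w)$ with $w\in\Gamma(D-\Phi)$. With \eqref{eqD2}, this gives
$$h(D+\Phi)\geq2h(D)-h(D-\Phi)-o(1)\geq h(D)+u-o(1).$$
Now \eqref{eqrank} and \eqref{eqrankgain} yield
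$$h(D+\Phi+[2u])\geq h(D)+2u+4u^2-o(1),$$
contradicting \eqref{eqD3}.
\end{proof}

\subsection{Proof of Proposition~\ref{propcritical}}

Let $0.499\leq\delta\leq0.5005$ and $P=e^{\delta L}$. Call a point $\fm$ of norm in $[P,2P]$ \emph{singular} if $\fm^2$ contains an irreducible element of $V$.

\begin{lemma}\label{lemoncurve}
Let $A$ be admissible. Let $\Sigma$ be the set of singular points $\fm$ that are covered by $B[0.71]$ and satisfy $A\in\fm\setminus J_\fm$. Then $\#\Sigma\leq e^{0.472L}$ for large $n$.
\end{lemma}

\begin{proof}
Each $\fm\in\Sigma$, of norm $p$, gives an invertible prime $\fp$ of $R$. Let $\Omega$ be the set of $t$ with $\prod t_\iota=1$ and $1/2\leq t_\iota\leq2$. For $t\in\Omega$, consider the class
$$C(\fp,t)=(\fp,\,p^{1/(m+1)}t)\in\mathcal G.$$
We bound the measure of the set $\mathcal C$ of all these classes in two ways.

Put $T_\iota=(n+1)H\max(1,|\iota\alpha|)^n$, so that $\deg(R,T)=2\lambda+o(1)$ by \eqref{eqgenus}. Let $f\in V\cap\fm^2$ be irreducible. Then $f(\alpha)$ is a nonzero element of $\fp^2$, and $|\iota f(\alpha)|\leq T_\iota$. Thus $f(\alpha)\in\Gamma(2C(\fp,t)+D_0)$, where $D_0=(R,4P^{-2/(m+1)}T)$ is independent of $\fp$ and $t$. The degree of $D_0$ is $\rho=2\lambda-2\delta+o(1)$, which lies in $[0,g]$. By Proposition~\ref{propmean},
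\begin{equation}\label{eqmeasure}
{\rm meas}(\mathcal C)\leq\mathcal N(\rho)\leq e^{((\rho-g)/2+3u+o(1))L}.
\end{equation}

For the lower bound, we first show that the fibres of $(\fp,t)\mapsto C(\fp,t)$ have size $e^{o(L)}$. If $C(\fp',t')=C(\fp,t)$, then $\fp'=a\fp$ for an element $a\in\Gamma(D_1)$ that determines $(\fp',t')$, where $D_1=(\fp^{-1},8)$. Multiplication by $A'(\alpha)$ sends $\Gamma(D_1^*)$ into the set of $v\in\fp$ with $|\iota v|\leq|\iota A'(\alpha)|$ for all $\iota$. Write such a $v$ as $w(\alpha)$, with $w\in\fm$ of degree at most $m$. Lagrange's formula
$$w(x)=\sum_\iota\frac{\iota v}{\iota A'(\alpha)}\cdot\frac{A(x)}{x-\iota\alpha}$$
shows that $\|w\|\leq n^3W$, since each $A(x)/(x-\iota\alpha)$ has norm at most $(m+2)\|A\|$. By Lemma~\ref{lemequi}, there are at most $e^{(\lambda^2-\delta+o(1))L}$ such $w$. Hence \eqref{eqRR} and \eqref{eqgenus} give $h(D_1)=o(1)$, as required.

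Now measure $\mathcal G$ using counting measure on ideals and Lebesgue measure in the coordinates $\log t_\iota$. Then $\Omega$ has volume at least $n^{-O(n)}$, and $\mathcal G$ has volume at most $n^{O(n)}\#\Pic(R)\Reg(R)$. By the class number formula for orders \cite[Theorem~I.12.12]{Neukirch},
$$\#\Pic(R)\Reg(R)\leq h_K\Reg_K\,[\widehat\OO_K^\times:\widehat R^\times]\leq h_K\Reg_K\,[\OO_K:R]\prod_{\ell\mid\Delta(A)}\Bigl(1-\frac1\ell\Bigr)^{-m-1}.$$
The product over primes $\ell$ is $L^{O(n)}$, and $h_K\Reg_K\leq L^{O(n)}|{\rm Disc}\,K|^{1/2}$ by \cite[Theorem~6.5]{Lenstra}. So the volume of $\mathcal G$ is at most $e^{(g+o(1))L}$. Therefore
$${\rm meas}(\mathcal C)\geq e^{-(g+o(1))L}\,\#\Sigma.$$
Comparing with \eqref{eqmeasure}, we obtain $\#\Sigma\leq e^{((g+\rho)/2+3u+o(1))L}$. Finally, $g=0.511225+o(1)$ and $\rho\leq0.432+o(1)$.
\end{proof}

By Lemmas~\ref{lemaux} and~\ref{lemoncurve}, at most $e^{(\lambda^2+0.472)L}\leq e^{0.99L}$ singular points are covered by $B[0.71]$. Since $0.501<0.71^2$, Lemma~\ref{lemcover} shows that only $O(e^{(2\delta-c_1)L})$ points of norm in $[P,2P]$ are not covered by $B[0.71]$. Here $c_1>0$ is absolute.

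Put $c=\min(c_1/8,10^{-4})$, and suppose that $|\delta-1/2|\leq c$. By the first two inequalities in \eqref{eqthree}, each $\fm^2$ contains at most $e^{(4c+o(1))L}$ irreducible elements of $V$. Summing over $O(L)$ dyadic ranges, we find that the number of polynomials counted in Proposition~\ref{propcritical} is at most
$$e^{(4c+o(1))L}\bigl(e^{0.99L}+e^{(1+2c-c_1)L}\bigr)\leq e^{(1-c)L}.$$
This completes the proof. \qed

\section{Discriminants with a very large square or cube factor}\label{secsieve}

\begin{lemma}\label{lempencil}
Let $f\in V$ be irreducible, and let $w\in\Z[x]$ be nonzero of degree at most $n-2$. Then there is a positive integer $a\leq n^{O(1)}$ such that $\Delta(f+t(x-a)w)$, as a polynomial in $t$, has a simple complex root.
\end{lemma}

\begin{proof}
Put $\phi=f/w$. As $f$ and $w$ are coprime, the roots of $f+t(x-a)w$ correspond, with multiplicities, to the intersections of the graph $y=\phi(x)$ with the line $y=-t(x-a)$. The graph is an irreducible plane curve of degree $n$. By biduality, its bitangents and inflectional tangents are singular points of the dual curve, so there are $n^{O(1)}$ of them.

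The tangent at abscissa $x_0$ meets the axis $y=0$ at $\psi(x_0)$, where $\psi=x-\phi/\phi'$. This rational function is nonconstant, since $\phi$ is not linear. Exclude the values taken by $\psi$ at $\infty$, at the zeros and poles of $\phi$ and $\phi'$, and at the points of contact of bitangents and inflectional tangents. Some positive integer $a\leq n^{O(1)}$ is not excluded. Write $a=\psi(x_0)$ and $t_0=-\phi'(x_0)$.

Then $x_0$ is the only multiple root of $f+t_0(x-a)w$. It is a double root, and $(x_0-a)w(x_0)\neq0$. For $t$ near $t_0$, it splits into two roots at distance $\asymp|t-t_0|^{1/2}$. So the discriminant has a simple zero at $t_0$.
\end{proof}

\begin{proposition}\label{propsieve}
Fix $\eta\in(0,1/2)$ and $e\in\{2,3\}$. Let $\mathcal B$ be the set of irreducible $f\in V$ for which $\Delta(f)=k_0ky^e$, with integers $k_0,k,y$ satisfying the following conditions:
\begin{itemize}
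\item $|k_0|\leq L$ and $1\leq k\leq H^{(1/2-\eta)n}$;
\item $k$ is a product of at most $(\log L)^{3/2}$ distinct primes, each of which is the norm of a point $\fm$ with $f\in J_\fm$.
\end{itemize}
Then $\#\mathcal B=o(\#V)$.
\end{proposition}

\begin{proof}
For $f\in\mathcal B$, choose such a factorization, and one such point for each prime factor of $k$. Let $J$ be the intersection of the corresponding ideals $J_\fm$. It contains $f$ and has index $k^2$. By the pigeonhole principle, $J$ contains a nonzero $w\in B(n-1,H^{1-\eta})$, which we choose as a function of $J$ alone. Choose $a$ by Lemma~\ref{lempencil}, and call $(J,k_0,a)$ the \emph{type} of $f$. The type determines both $k$ and $v=(x-a)w$.

Let $T=\lfloor H^{\eta/2}\rfloor$. We count the pairs $(f,t)$, with $f\in\mathcal B$ and $1\leq t\leq T$, for which $F=f+tv$ has nonzero discriminant. There are at least $(T-2n)\#\mathcal B$ of them, and each has $F\in V^+\cap J$.

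Conversely, fix $F\in V^+$ with $\Delta(F)\neq0$. Only $L^{O(1)}$ points $\fm$ have $F\in J_\fm$. So the number of possible types is at most
$$\exp\bigl(O((\log L)^{5/2})\bigr)=H^{o(1)}.$$
Fix a type that occurs. Then $D(t)=\Delta(F-tv)$ has a simple root, degree at most $2n$, and coefficients of size $e^{O(L)}$. For each $t$ that we are counting, $D(t)/(k_0k)$ is an $e$th power.

Consider the primes $\ell\equiv1\pmod6$ with $n^3<\ell\leq\sqrt T$. Discard those that divide $k_0k$, the leading coefficient of $D$, or the discriminant of the squarefree part of $D$. This removes $L^{O(1)}$ primes and leaves $\gg\sqrt T/\log T$. Modulo each remaining $\ell$, the polynomial $D$ still has a simple root. By Weil's bound for multiplicative character sums, $D(t)/(k_0k)$ is an $e$th power modulo $\ell$ for at most $\ell/e+O(n\sqrt\ell)\leq2\ell/3$ classes of $t$. The large sieve then leaves $O(\sqrt T\log T)$ values of $t$. (For both tools, see~\cite{IK}.) Therefore
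$$(T-2n)\,\#\mathcal B\leq H^{o(1)}\sqrt T\,\#V^+,$$
and the proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{secmain}

Let $c$ be the constant of Proposition~\ref{propcritical}.

\begin{proof}[Proof of Theorem~\ref{thmtail}]
We may assume that $\epsilon<1/4$. For $p\leq H^{1/20}$, apply Lemma~\ref{lemequi} to the ideal $(p^2,x^n)$. With Yamamura's formula, it gives $\Pr(p^2\mid\Delta(f))\ll p^{-2}$. Now combine this with Propositions~\ref{propstrong}, \ref{propmedium}, \ref{propbelow} (with $\eta=c$), and~\ref{propcritical}. Outside an event of probability $O(1/M)+o(1)$, the polynomial $f$ is irreducible, satisfies Proposition~\ref{propmedium}(b), and has $p^2\nmid\Delta(f)$ for all primes $p$ with
$$M<p\leq H^{(1/2+c)n}.$$
By Lemma~\ref{lemlocal}, we may also assume that the part $k_0$ of $\Delta(f)$ consisting of its sign and its prime factors up to $M$ satisfies $|k_0|\leq L$.

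Since $|\Delta(f)|\leq H^{(2+o(1))n}$, at most one prime $p>M$ can have $p^2\mid\Delta(f)$, and then $p^4\nmid\Delta(f)$. In that case $\Delta(f)=k_0kp^e$, where $e\in\{2,3\}$ and $k$ is a product of primes dividing $\Delta(f)$ exactly once. Modulo each such prime, $\gcd(f,f')$ is linear, so the prime is the norm of a point $\fm$ with $f\in J_\fm$.

If $e=3$, then $k\leq H^{(1/2-2c)n}$. If $e=2$ and $p\geq H^{(3/4+\epsilon)n}$, then $k\leq H^{(1/2-\epsilon)n}$. Both events have probability $o(1)$ by Proposition~\ref{propsieve}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmcube} and~\ref{thmsquare}]
Fix $M$. Since $H/n\to\infty$, the reduction of $f$ modulo any fixed integer is uniformly distributed up to a factor $1+o(1)$. By Lemma~\ref{lemlocal}, the probability that $p^3\nmid\Delta(f)$ for all $p\leq M$ therefore tends to $\prod_{p\leq M}\beta_3(p)$. By Theorem~\ref{thmtail}, this probability differs from the probability that $\Delta(f)$ is cubefree by $O(1/M)+o(1)$. Letting $M\to\infty$ proves Theorem~\ref{thmcube}.

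Theorem~\ref{thmsquare}(a) follows in the same way, using the condition $p^2\nmid\Delta(f)$ at the primes $p\leq M$. For part (b), we use Lenstra's local density $1-p^{-2}$ and the fact that the square of the index divides $\Delta(f)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corfields}]
Suppose that $f$ satisfies the conclusion of Proposition~\ref{propstrong}, and that $p^2\mid\Delta(f)$ for an exceptional prime $p$. Then $f\in\fm^2$ for a point $\fm$ of norm $p$, so $\Z[x]/(f)$ is not maximal at $p$. The field $K=\Q[x]/(f)$ thus has absolute discriminant at most $|\Delta(f)|/p^2\leq e^{(1-2c+o(1))L}$. By hypothesis, there are at most $e^{(1-c)L}$ such fields when $n$ is large.

Each field arises from only $e^{o(L)}$ elements of $V$. Indeed, a root $\theta\in\OO_K$ of $f$ satisfies $\prod_\iota\max(1,|\iota\theta|)\leq nH$. Rounding each factor up to a power of $2$ places $\theta$ in one of $L^{O(n)}$ boxes $\{|\iota\theta|\leq t_\iota\}$ with $\prod t_\iota\leq2^nnH$. Each box can be cut into $e^{O(n)}\prod t_\iota=e^{o(L)}$ pieces within which all differences have norm less than $1$, and such a piece contains at most one element of $\OO_K$. Hence an exceptional prime occurs with probability $o(1)$.
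\end{proof}

\end{document}
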